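# Extending C(K)-valued operators from subspaces of L_p and of UMD spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johnson and Zippin asked in 1995 whether every operator from a subspace of $L_p$, $1<p\ne2<\infty$, into a $C(K)$ space extends to $L_p$. We prove that it does, and that the same holds in every separable UMD space. The optimal constant for real $L_p[0,1]$ is Choi's martingale constant $c_p$. More generally, for separable $X$ the extension constant of $L_p([0,1];X)$ equals the constant of $X$-valued martingale transforms with multipliers in $\{0,1\}$. We also determine exactly which nonseparable spaces $L_p(\mu)$ have the extension property for all subspaces.

## 1. Introduction

Scalars $\mathbb K$ are real or complex, subspaces are closed, and $K$ denotes a compact Hausdorff space. Throughout, $1<p<\infty$ and $1/p+1/q=1$.

A pair $E\subset X$ of Banach spaces has the *extension property* (EP) if every operator $T:E\to C(K)$, for every $K$, has a bounded linear extension $\widetilde T:X\to C(K)$. Let $\operatorname{ext}(E,X)$ be the infimum of those $\lambda$ for which one can always achieve $\|\widetilde T\|\le\lambda\|T\|$. Put
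$$\operatorname{ext}(X)=\sup_{E\subset X}\operatorname{ext}(E,X).$$

Johnson and Zippin [JZ2, Problem 4.1] asked:

> If $E$ is a subspace of $X$ and $X$ is reflexive, does $(E,X)$ have the E.P.? What if $X$ is superreflexive? What if $X$ is $L_p$, $1<p\neq2<\infty$?

### Previous results

- Lindenstrauss and Pełczyński [LP] proved $\operatorname{ext}(c_0)=1$, and Johnson and Zippin [JZ1] extended this to $c_0(\Gamma)$. Zippin [Z] proved $\operatorname{ext}(\ell_p)=1$.
- Johnson and Zippin [JZ2] proved the EP for weak\*-closed subspaces of $\ell_1$. They also showed that norm-preserving extension can fail in $L_p$ for $p\ne2$.
- Kalton [K1] characterized the separable spaces with $\operatorname{ext}(X)=1$. These include suitable renormings of the Orlicz sequence spaces with separable dual.
- Kalton [K2] answered the first two questions negatively, by embedding $\ell_p$ in a superreflexive space $X$ so that $(\ell_p,X)$ fails the EP. He also proved that $(\ell_p,X)$ has the EP when $X$ is a UMD space with suitable unconditional structure, such as an unconditional basis. He called the appearance of the UMD condition "quite mysterious"; see the account in [W, §6].

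To my knowledge, the question for arbitrary subspaces of $L_p$ has remained open.

### New results

Let $\beta_p(X)\le\infty$ be the least $\beta$ such that
$$\Big\|\sum_{k=0}^n\theta_kd_k\Big\|_{p}\le\beta\Big\|\sum_{k=0}^nd_k\Big\|_{p}\tag{1}$$
for all numbers $\theta_k\in\{0,1\}$ and all $X$-valued martingale difference sequences on finite probability spaces. The initial value $d_0$ need not have mean zero. Thus $X$ is UMD exactly when $\beta_p(X)<\infty$.

**Theorem 1.** *Let $X$ be a UMD space, $E\subset X$ any subspace, and $\lambda>\beta_p(X)$. Every operator $T:E\to C(K)$ with separable range extends to $X$ with norm at most $\lambda\|T\|$. In particular, $\operatorname{ext}(X)\le\beta_p(X)$ if $X$ is separable.*

This answers the $L_p$ question affirmatively. No basis or approximation property is assumed of $E$ or $X$. The theorem also covers, for example, the Schatten classes $S_p$ and the spaces $L_p(L_r)$, $1<r<\infty$.

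The next result shows that the constant is sharp, and it explains the role of UMD.

**Theorem 2.** *For every nonzero separable Banach space $X$,*
$$\operatorname{ext}\big(L_p([0,1];X)\big)=\beta_p(X).$$
*Moreover, $X$ is UMD if and only if $(E,L_p([0,1];X))$ has the EP for every subspace $E$.*

The number $\beta_p(\mathbb R)$ is the constant $c_p$ determined by Choi [C]. So for real scalars
$$\operatorname{ext}(L_p[0,1])=c_p .$$
Burkholder's sharp inequality [B1] gives $(p^*-1)/2\le c_p\le p^*/2$, where $p^*=\max(p,q)$.

Separability cannot be dropped, and we obtain a complete answer for arbitrary measures.

**Theorem 3.** *Let $p\neq2$ and let $\mu$ be any measure.*

*(a) If $L_p(\mu|_A)$ is separable for every set $A$ of finite measure, then $\operatorname{ext}(L_p(\mu))\le\beta_p(\mathbb K)$.*

*(b) Otherwise $L_p(\mu)$ has a subspace $E$ of density $\aleph_1$ such that $(E,L_p(\mu))$ fails the EP.*

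Section 7 records a by-product: every separable UMD space embeds in a reflexive space with an unconditional basis.

### Method

The reduction in Lemma 4 parallels the idea used by Kim and Lee [KL] for the Bishop–Phelps–Bollobás property, which goes back to Benyamini (see [BL, Proposition 4.22]). An operator into $C(K)$ is a weak\*-continuous map from $K$ into a dual space. Composing this map with a *nonlinear* weak\*-continuous map gives another *linear* operator. Kim and Lee compose with a weak\*-continuous approximate nearest point map onto the dual ball.

Our construction can be restated in similar terms, with the annihilator $E^\perp$ in place of the dual ball. For separable UMD spaces it gives a weak\*-continuous map $r:B_{X^*}\to E^\perp$, of the form $r(y)=y-\Phi(y|_E)$, with
$$\|y-r(y)\|\le\lambda\operatorname{dist}(y,E^\perp).$$
The map $\Phi$ is a selector in the sense of Zippin [Z]. In [KL], weak\* continuity and norm control are reconciled by uniform monotonicity or uniform convexity. Here this is done by Burkholder's extremal function [B1, B2], whose concavity properties make it weakly semicontinuous in the directions we need.

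## 2. Preliminaries

We use the following standard facts; see [HNVW, Chapter 4].

- UMD spaces are reflexive, and finiteness of $\beta_p(X)$ does not depend on $p$.
- $\beta_q(X^*)=\beta_p(X)$, since the adjoint of a martingale transform is the same transform.
- The constant $\beta_p$ does not increase on passing to subspaces or, by duality, to quotients.
- $\beta_p(L_p(\mu;X))\le\beta_p(X)$, by Fubini's theorem.

A *selector* for $E\subset X$ is a weak\*-to-weak\* continuous map $\Phi:B_{E^*}\to X^*$ with $\Phi(z)|_E=z$ for all $z$.

**Lemma 4** (Zippin [Z]). *If there is a selector with values in $\lambda B_{X^*}$, then every $T:E\to C(K)$ extends with norm at most $\lambda\|T\|$. Conversely, an extension of norm $\lambda$ of the canonical map $j:E\to C(B_{E^*},w^*)$ yields such a selector.*

*Proof.* For $\|T\|=1$, put $(\widetilde Tx)(t)=\Phi(T^*\delta_t)(x)$. Conversely, if $\tilde\jmath$ extends $j$, put $\Phi(z)=\tilde\jmath^{\,*}\delta_z$. ∎

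In particular, the EP is equivalent to $\operatorname{ext}(E,X)<\infty$. We also use two classical theorems.

**Minimax theorem** (Sion [S]). Let $D,V$ be nonempty convex subsets of topological vector spaces, with $D$ compact. Let $H:D\times V\to\mathbb R$ be convex and lower semicontinuous in the first variable, and concave and upper semicontinuous in the second. Then $\min_D\sup_VH=\sup_V\min_DH$.

**Selection theorem** (Michael [M]). Let $F$ assign to each point of a metrizable space a nonempty closed convex subset of a Banach space. Suppose that $F$ is lower semicontinuous, that is, $\{z:F(z)\cap W\ne\emptyset\}$ is open for every open $W$. Then $F$ has a continuous selection.

## 3. The Burkholder function

Let $Y$ be a UMD space, $\beta=\beta_q(Y)$ and $\lambda>\beta$. For $b,v\in Y$ define
$$H(b,v)=\sup\ \mathbb E\Big[\Big\|b+\sum_{k\text{ even}}d_k\Big\|^q-\lambda^q\Big\|v+\sum_{k}d_k\Big\|^q\Big].$$
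The supremum is over all $Y$-valued martingale difference sequences $d_1,\dots,d_n$ on finite probability spaces with $\mathbb Ed_1=0$.

**Lemma 5.** *There are constants $c>0$ and $M\ge1$ such that the following hold for all $b,v\in Y$.*

*(a) $H(b,v)\ge\|b\|^q-\lambda^q\|v\|^q$.*

*(b) $H(b,v)\le c\,(M^q\|b\|^q-\|v\|^q)$ and $H(v,v)\le-c\|v\|^q$.*

*(c) The function $y\mapsto H(y,v)$ is convex and weakly lower semicontinuous.*

*(d) The functions $y\mapsto H(b,v+y)$ and $y\mapsto H(b+y,v+y)$ are concave and weakly upper semicontinuous.*

*Moreover, $H$ is Lipschitz on bounded subsets of $Y\times Y$.*

*Proof.* For (a), take all $d_k=0$.

For (b), write $f=v+\sum_kd_k$ and $g=\sum_{k\text{ even}}d_k$. Apply (1), with exponent $q$ and $d_0=v$, once with $\theta_0=0$ and once with $\theta_0=1$. This gives
$$\|g\|_q\le\beta\|f\|_q,\qquad\|v+g\|_q\le\beta\|f\|_q.$$
Also $\|f\|_q\ge\|v\|$ by Jensen's inequality.

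Fix $\gamma\in(\beta,\lambda)$. Put $c=\lambda^q-\gamma^q$ and $C=(\gamma/(\gamma-\beta))^q$. For $s,t\ge0$ we have $(s+\beta t)^q\le Cs^q+\gamma^qt^q$, as one sees by considering whether $s\le(\gamma-\beta)t$. Hence
$$\|b+g\|_q^q-\lambda^q\|f\|_q^q\le C\|b\|^q-c\|v\|^q,\qquad \|v+g\|_q^q-\lambda^q\|f\|_q^q\le-c\|v\|^q.$$
Choose $M\ge1$ with $cM^q\ge C$. This proves (b).

The function in (c) is a supremum of convex functions, so it is convex.

For the concavity in (d), let $\theta\in\{0,1\}$ and $y=ty_1+(1-t)y_2$ with $0<t<1$. Let $\eta$ equal $y_1-y$ on an event of probability $t$, and $y_2-y$ on its complement. Then $\mathbb E\eta=0$. Start a difference sequence with $(d_1,d_2)=(\eta,0)$ if $\theta=0$, and with $(d_1,d_2)=(0,\eta)$ if $\theta=1$. On the $i$-th event, continue with a nearly optimal sequence for $H(b+\theta y_i,v+y_i)$. Shift its indices by two, and pad with zeros so that the two continuations have equal length. This shows that
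$$H(b+\theta y,v+y)\ge tH(b+\theta y_1,v+y_1)+(1-t)H(b+\theta y_2,v+y_2).$$

By (a) and (b), $H$ is bounded on bounded sets. Being convex in one variable and concave in the other, it is Lipschitz on bounded sets. Finally, a norm-continuous convex function is weakly lower semicontinuous, and a norm-continuous concave function is weakly upper semicontinuous. ∎

## 4. Construction of the selector

**Proposition 6.** *Let $X$ be a separable UMD space, $E\subset X$, and $\lambda>\beta_p(X)$. There is a selector $\Phi$ with $\|\Phi(z)\|\le\lambda\|z\|$ for all $z\in B_{E^*}$.*

*Proof.* Put $Y=X^*$, so that $\lambda>\beta_q(Y)$, and let $H$ be as in Section 3. All the spaces involved are reflexive, so weak and weak\* topologies agree. The balls of $Y$ and $E^*$ are weakly compact and metrizable.

For $z\in E^*$ let $Y_z=\{y\in Y:y|_E=z\}$, and define
$$G(b)=\sup_{v\in Y_z}H(b,v)\quad(b\in Y_z),\qquad F(z)=\{b\in Y_z:G(b)\le0\}.$$
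On each $Y_z$ the function $G$ is finite, convex and weakly lower semicontinuous. Take for $v$ a Hahn–Banach extension of $z$ and use Lemma 5(a). This gives
$$\|b\|\le\lambda\|z\|\qquad\text{for all }b\in F(z).\tag{2}$$
So $F(z)$ is convex and weakly compact. It suffices to find a weakly continuous selection of $F$ on $B_{E^*}$.

The minimax theorem and Lemma 5(c),(d) give the following alternative.

> **(A)** Let $D\subset Y_z$ be nonempty, convex and weakly compact, and let $\alpha\in\mathbb R$. Either some $b\in D$ has $G(b)\le\alpha$, or some $v\in Y_z$ has $H(b,v)>\alpha$ for all $b\in D$.

**Step 1. For each $z$ there is $b\in Y_z$ with $G(b)\le-c\|z\|^q$.**

Apply (A) with $D=Y_z\cap(M+1)\|z\|B_Y$ and $\alpha=-c\|z\|^q$. The set $D$ contains a Hahn–Banach extension $b_0$ of $z$.

Suppose that the second alternative holds, with some $v\in Y_z$. From $H(b_0,v)>\alpha$ and Lemma 5(b) we get $\|v\|^q<(M^q+1)\|z\|^q$. Hence $v\in D$, and so
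$$H(v,v)>-c\|z\|^q\ge-c\|v\|^q.$$
This contradicts Lemma 5(b), and Step 1 follows.

In particular, every $F(z)$ is nonempty, and $F(0)=\{0\}$ by (2).

**Step 2. $F$ is lower semicontinuous on $B_{E^*}$ for the weak topologies.**

Suppose not. Then there are $z_n\to z$ weakly in $B_{E^*}$, and a weakly open set $W$ that meets $F(z)$ but meets no $F(z_n)$.

Choose $b\in F(z)\cap W$. If $z=0$, then $b=0$. If $z\neq0$, move $b$ slightly towards the point given by Step 1; by convexity we may then assume $G(b)<0$. Let $W_0\subset W$ be a closed convex weak neighbourhood of $b$.

Choose $w_n\in Y_{z_n}\cap B_Y$. After passing to a subsequence, $w_n$ converges weakly to some $w\in Y_z\cap B_Y$. The vectors
$$a_n=b+w_n-w$$
lie in $Y_{z_n}$, converge weakly to $b$, and have norm at most $R:=\lambda+2$. We may assume that they all lie in $W_0$. The set
$$D_n=Y_{z_n}\cap W_0\cap3MR\,B_Y$$
is then convex and weakly compact, contains $a_n$, and misses $F(z_n)$. By (A) with $\alpha=0$, there is $v_n\in Y_{z_n}$ such that
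$$H(b',v_n)>0\qquad\text{for all }b'\in D_n.\tag{3}$$

Taking $b'=a_n$ and using Lemma 5(b), we get $\|v_n\|\le MR$. After passing to a further subsequence, $v_n$ converges weakly to some $v\in Y_z$ with $\|v\|\le MR$. Put
$$b_n=b+(v_n-v).$$
Then $b_n\in Y_{z_n}$, $b_n\to b$ weakly, and $\|b_n\|\le\lambda+2MR\le3MR$. So for large $n$ we have $b_n\in D_n$, and hence $H(b_n,v_n)>0$ by (3).

The pair $(b_n,v_n)$ is obtained from $(b,v)$ by adding the same vector $v_n-v$ to both coordinates, and these vectors are weakly null. Therefore Lemma 5(d) gives
$$0\le\limsup_nH(b_n,v_n)\le H(b,v).$$

If $z\ne0$, this contradicts $H(b,v)\le G(b)<0$.

If $z=0$, then $b=0$, and $H(0,v)\ge0$ forces $v=0$ by Lemma 5(b). Thus $b_n=v_n$, and $H(v_n,v_n)>0$ for large $n$. This again contradicts Lemma 5(b).

**Step 3. Selection.**

Let $(x_k)$ be dense in $B_X$, and define $J:Y\to\ell_2$ by $Jy=(2^{-k}y(x_k))_k$. The linear map $J$ is a homeomorphism from $(\lambda B_Y,w)$ onto a norm-compact set. So $z\mapsto JF(z)$ is lower semicontinuous on $(B_{E^*},w)$, with nonempty compact convex values. Michael's theorem gives a continuous selection $\sigma$. Then $\Phi=J^{-1}\circ\sigma$ is a selector, and (2) is the required bound. ∎

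**Proof of Theorem 1.** For separable $X$, combine Proposition 6 and Lemma 4.

In general, let $N=\ker T$. The reflexive space $E/N$ admits an injective operator into a separable space, so countably many functionals separate its points. By reflexivity their span is norm dense in $(E/N)^*$. Hence $E/N$ is separable.

By Lindenstrauss's theorem [L], every separable subspace of a reflexive space lies in a separable subspace that is the range of a norm-one projection. Choose such a subspace $X_0$ with $E/N\subset X_0\subset X/N$. Since $\beta_p(X_0)\le\beta_p(X)$, the operator induced by $T$ on $E/N$ extends to $X_0$ with norm at most $\lambda\|T\|$. Compose this extension with the contractions $X\to X/N\to X_0$. ∎

## 5. The constant is exact

Let $X$ be any nonzero Banach space. Let $\Omega=[0,1]^{\mathbb N\times\mathbb N}$ carry the product measure, with coordinate functions $\xi_{k,i}$. Then $L_p(\Omega;X)$ is isometric to $L_p([0,1];X)$.

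Let $\mathcal F_k=\sigma(\xi_{j,i}:j\le k,\ i\in\mathbb N)$, with $\mathcal F_0$ trivial. Put $\Delta_k=\mathbb E(\cdot|\mathcal F_k)-\mathbb E(\cdot|\mathcal F_{k-1})$ and
$$E=\overline{\operatorname{span}}\ \bigcup_{m\ge1}\Delta_{2m}L_p(\Omega;X).$$

**Proposition 7.** *If $E\subset L_p(\Omega;X)$ has a selector $\Phi$ bounded by $\lambda$, then $\beta_p(X)\le\lambda$.*

*Proof.* We first put an instance of (1) into a convenient form. Multiply all differences by one independent random sign, revealed at time $0$. This makes the initial value mean zero and changes neither side of (1). Next, reindex and insert zero differences so that the sequence is $d_1,\dots,d_{2n}$, with $\theta_k=1$ exactly for even $k$. Finally, realize its joint distribution on $[0,1]^{2n}$ by simple functions $d_k(t_1,\dots,t_k)$ with $\int_0^1d_k\,dt_k=0$.

Let $g:[0,1]^{2n}\to X^*$ be a simple function with $\|g\|_q\le1$. Let $g_k(t_1,\dots,t_k)$ be its integral over the remaining variables, and put
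$$a_k=\int\langle g,d_k\rangle=\int\langle g_k,d_k\rangle.$$
Such functions $g$ norm the simple function $\sum_md_{2m}$. So it suffices to prove
$$\Big|\sum_{m=1}^na_{2m}\Big|\le\lambda\Big\|\sum_{k=1}^{2n}d_k\Big\|_p.\tag{4}$$

For a string $s=(i_1,\dots,i_k)$ of positive integers with $k\le2n$, define functions on $\Omega$ by
$$d_s=d_k(\xi_{1,i_1},\dots,\xi_{k,i_k}),\qquad g_s=g_k(\xi_{1,i_1},\dots,\xi_{k,i_k}),\qquad f_s=\sum_{l=1}^kd_{(i_1,\dots,i_l)}.$$
For the empty string, $g_\emptyset=\int g$ and $f_\emptyset=0$. We write $si$ for $s$ followed by $i$. Regard $g_s$ as a functional of norm at most one on $L_p(\Omega;X)$, and put
$$u_s=\Phi(g_s|_E).$$

Fix $s$ of length $k<2n$. The functions $d_{si}$ and $g_{si}-g_s$ are $\mathcal F_{k+1}$-measurable and have conditional mean zero given $\mathcal F_k$. Each of the sequences $(d_{si})_i$ and $(g_{si}-g_s)_i$ is uniformly bounded, takes values in a fixed finite-dimensional space, and is conditionally independent given $\mathcal F_k$. Its scalar coordinates are therefore uniformly bounded orthogonal sequences, and so they are weakly null in $L_p$ and in $L_q$. Thus, as $i\to\infty$,
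$$d_{si}\to0\ \text{ weakly},\qquad g_{si}\to g_s\ \text{ weak}^*.\tag{5}$$

Suppose now that $k$ is even. Then $g_{si}-g_s$ is a martingale difference of odd index, so it annihilates $E$. Hence $u_{si}=u_s$. By (5), applied to $si$, and the continuity of $\Phi$, for each fixed $i$ we have
$$u_{sij}\to u_s\ \text{ weak}^*\qquad(j\to\infty).\tag{6}$$

Let $\delta>0$. We build a string two entries at a time. Suppose $s$ of length $2m-2$ has been chosen. By (5), choose $i$ with $|u_s(d_{si})|<\delta$. By (6), choose $j$ so that $s'=sij$ satisfies
$$|(u_{s'}-u_s)(f_s+d_{si})|<\delta.$$
Since $d_{s'}\in E$, we have $u_{s'}(d_{s'})=\mathbb E\langle g_{s'},d_{s'}\rangle=a_{2m}$. As $f_{s'}=f_s+d_{si}+d_{s'}$, it follows that
$$|u_{s'}(f_{s'})-u_s(f_s)-a_{2m}|<2\delta.$$

After $n$ steps we obtain a string $s$ of length $2n$ with
$$\Big|\sum_{m=1}^na_{2m}\Big|\le|u_s(f_s)|+2n\delta\le\lambda\|f_s\|_p+2n\delta.$$
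The function $f_s$ has the same distribution as $\sum_kd_k$. Letting $\delta\to0$ gives (4). ∎

**Proof of Theorem 2.** Lemma 4 and Proposition 7 give $\operatorname{ext}(E,L_p(\Omega;X))\ge\beta_p(X)$. In particular, the EP for this single pair forces $X$ to be UMD.

Conversely, let $X$ be separable and UMD. Then Theorem 1 gives
$$\operatorname{ext}(L_p([0,1];X))\le\beta_p(L_p([0,1];X))\le\beta_p(X).\qquad∎$$

## 6. Arbitrary measures

### Proof of Theorem 3(a)

We use a standard decomposition into separable pieces; compare [JZ1].

Take a maximal family $(A_i)_{i\in I}$ of sets of finite positive measure with pairwise null intersections. Then $L_p(\mu)=(\bigoplus_{i\in I}X_i)_p$, where each $X_i=L_p(\mu|_{A_i})$ is separable. Fix a subspace $E$.

For $J\subset I$ let $P_J$ be the coordinate projection. Call $J$ *reducing* if $P_JE\subset E$. Reducing sets are closed under complements and finite intersections. They are also closed under arbitrary unions, because $E$ is closed.

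We claim that every countable $J_1\subset I$ lies in a countable reducing set. Given a countable $J_k$, choose a countable set $D_k\subset B_E$ with $P_{J_k}D_k$ dense in $P_{J_k}B_E$. Let $J_{k+1}$ be the union of $J_k$ and the supports of the members of $D_k$. Put $J=\bigcup_kJ_k$.

For $x\in B_E$, choose $x_k\in D_k$ with $\|P_{J_k}(x_k-x)\|<1/k$. The sequence $(x_k)$ is bounded, is supported in $J$, and converges coordinatewise to $P_Jx$. So it converges weakly to $P_Jx$, and $P_Jx\in E$. This proves the claim.

It follows that a maximal disjoint family $\mathcal J$ of nonempty countable reducing sets covers $I$. Otherwise we could intersect the complement of its union with a countable reducing set containing an omitted point. Writing $E_J=P_JE$, we get
$$E=\Big(\bigoplus_{J\in\mathcal J}E_J\Big)_p,\qquad E^*=\Big(\bigoplus_{J\in\mathcal J}E_J^*\Big)_q.$$

Let $\lambda>\beta_p(\mathbb K)$. Proposition 6 gives selectors $\Phi_J$ for $E_J\subset P_JL_p(\mu)$ with $\|\Phi_J(z)\|\le\lambda\|z\|$. Define
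$$\Phi\big((z_J)_J\big)=\big(\Phi_J(z_J)\big)_J.$$
Then $\|\Phi(z)\|\le\lambda\|z\|$ and $\Phi(z)|_E=z$. The map $\Phi$ is bounded and each of its coordinates is weakly continuous, so it is weakly continuous. Now apply Lemma 4. ∎

### Proof of Theorem 3(b)

By Maharam's theorem, the $L_p$ space of a finite measure, if nonseparable, contains $L_p([0,1]\times[0,1]^{\omega_1})$ isometrically. The latter space contains
$$X=\ell_p(\ell_2(\omega_1)).$$
Indeed, take the span of the functions $\varphi_a\otimes g_\gamma$, where the $\varphi_a\in L_p[0,1]$ are normalized and disjointly supported, and the $g_\gamma$ are independent standard Gaussians. Failure of the EP passes to superspaces. So it suffices to find $E\subset X$ of density $\aleph_1$ with no selector.

**The subspace.** Let $u_{a,\gamma}$, for $a\in\mathbb N$ and $\gamma<\omega_1$, be the unit vectors of $X$. Let $u^*_{a,\gamma}$ be the unit vectors of $X^*=\ell_q(\ell_2(\omega_1))$. Partition $\omega_1$ into uncountable sets $\Gamma_e$, indexed by the edges $e=\{a,b\}$ of the complete graph on $\mathbb N$. For $\gamma\in\Gamma_{\{a,b\}}$ put
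$$x_\gamma=u_{a,\gamma}+u_{b,\gamma}.$$
Let $E$ be the closed span of all the $x_\gamma$. Their biorthogonal functionals are
$$z_\gamma=u^*_{a,\gamma}|_E=u^*_{b,\gamma}|_E.$$
Every sequence of distinct $z_\gamma$ is weak\* null.

Suppose that $\Phi$ is a selector bounded by $\lambda$. Fix $n$ and put
$$\rho=\min(n^{1/2},n^{1/q}),\qquad R=\max(n^{1/2},n^{1/q}),\qquad\Psi(z)=\rho\,\Phi(z/\rho)\quad(\|z\|\le\rho).$$
Then $\Psi$ is weak\*-continuous, $\Psi(z)|_E=z$, and $\|\Psi(z)\|\le\lambda\rho$.

**Choosing a star.** We have $\Psi(z_\gamma)(x_\gamma)=1$. So each edge $e$ has an endpoint $h(e)$, which we call its head, and an uncountable set $\Gamma'_e\subset\Gamma_e$ such that
$$|\Psi(z_\gamma)(y_\gamma)|\ge\tfrac12\quad(\gamma\in\Gamma'_e),\qquad\text{where }y_\gamma=u_{h(e),\gamma}.\tag{7}$$

In the resulting tournament on $\{1,\dots,2n+1\}$, the average in-degree and the average out-degree both equal $n$. If $q>2$, choose distinct edges $e_1,\dots,e_n$ with a common head. If $q<2$, choose them with a common tail, so that their heads are distinct. Write $\Lambda_j=\Gamma'_{e_j}$. In both cases, for all $\gamma_j\in\Lambda_j$ and $y^*\in X^*$,
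$$\|y^*\|\ge R\min_j|y^*(y_{\gamma_j})|.\tag{8}$$

Call a set $A\subset\bigcup_j\Lambda_j$ *admissible* if it has at most one point in each $\Lambda_j$, and put $z_A=\sum_{\gamma\in A}z_\gamma$. The edges $e_1,\dots,e_n$ form a star. Representing every $z_\gamma$ at the centre gives an extension of $z_A$ of norm $|A|^{1/2}$. Representing every $z_\gamma$ at its leaf gives one of norm $|A|^{1/q}$. Hence $\|z_A\|\le\rho$, and $\Psi(z_A)$ is defined.

**A free-set argument.** The next step is in the spirit of Avilés and Marciszewski [AM]. For admissible $A$ disjoint from $\Lambda_j$, let
$$S_j(A)=\Big\{\gamma\in\Lambda_j:\ \big|(\Psi(z_A+z_\gamma)-\Psi(z_A))(y_\eta)\big|>\tfrac1{4n}\text{ for some }\eta\in A\Big\}.$$
This set is finite, by the weak\* continuity of $\Psi$.

For $j=1,\dots,n$ in turn, choose a countably infinite set $C_j\subset\Lambda_j$ that misses $S_j(A)$ for every admissible $A\subset C_1\cup\dots\cup C_{j-1}$. This is possible because only countably many points are excluded. Then, for $j=n,\dots,1$ in turn, choose
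$$\gamma_j\in C_j\setminus S_j(\{\gamma_{j+1},\dots,\gamma_n\}).$$

Let $A=\{\gamma_1,\dots,\gamma_n\}$ and fix $j$. Build $A$ from $\{\gamma_j\}$ by adding $\gamma_{j+1},\dots,\gamma_n$ in that order, and then $\gamma_{j-1},\dots,\gamma_1$ in that order. Each time a point $\gamma_k$ is added to the current set $B$, we have $\gamma_k\notin S_k(B)$. For $k>j$ this holds by the choice of $C_k$, and for $k<j$ by the choice of $\gamma_k$.

So each addition changes $\Psi(z_B)(y_{\gamma_j})$ by at most $1/(4n)$. By (7), $|\Psi(z_A)(y_{\gamma_j})|\ge1/4$ for every $j$. Now (8) gives $R/4\le\lambda\rho$, that is,
$$n^{|1/2-1/q|}\le4\lambda.$$
Since $q\ne2$, this fails for large $n$. By Lemma 4, $(E,X)$ fails the EP. ∎

## 7. A by-product

The weak semicontinuity in Lemma 5(d) has a structural consequence that I have not seen recorded.

A *normalized weakly null tree* is a family of unit vectors, indexed by the finite increasing sequences of integers, in which the immediate successors of each node form a weakly null sequence. Johnson and Zheng [JZh] proved the following. Suppose that $Y$ is separable and reflexive and that, for some $C$, every such tree in $Y$ has a $C$-unconditional branch. Then $Y$ embeds in a reflexive space with an unconditional basis.

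**Corollary 8.** *Every separable UMD space embeds in a reflexive space with an unconditional basis. In particular, every infinite-dimensional UMD space contains an unconditional basic sequence.*

*Proof.* Let $Y$ be separable and UMD, and take $H$ as in Section 3 with $q=2$. By Lemma 5(a),(b), $H(0,0)=0$.

Given a normalized weakly null tree, choose a branch $(x_k)$ inductively so that
$$H(b+\theta ax_k,\,v+ax_k)\le H(b,v)+2^{-k-1}$$
whenever $\theta\in\{0,1\}$, $|a|\le1$, and $b,v$ lie in the compact set $\{\sum_{j<k}a_jx_j:|a_j|\le1\}$. For $k=1$ this holds by Lemma 5(b). For $k>1$ and fixed $(\theta,a,b,v)$, Lemma 5(d) gives the inequality, with any prescribed positive error, for all but finitely many successors of $x_{k-1}$. Compactness and the Lipschitz property of $H$ make the choice uniform in $(\theta,a,b,v)$.

Let $(a_k)$ be finitely supported with $\max|a_k|=1$, and let $\theta_k\in\{0,1\}$. Summing these inequalities and using Lemma 5(a), we get
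$$\Big\|\sum\theta_ka_kx_k\Big\|^2\le\lambda^2\Big\|\sum a_kx_k\Big\|^2+\tfrac12.$$
Take $\theta$ supported on one index with $|a_k|=1$. This shows that $\lambda^2\|\sum a_kx_k\|^2\ge\frac12$. Hence, for every $\theta$,
$$\Big\|\sum\theta_ka_kx_k\Big\|\le\sqrt2\,\lambda\Big\|\sum a_kx_k\Big\|.$$
So the branch is unconditional with a constant depending only on $\lambda$, and the Johnson–Zheng theorem applies. The last assertion follows because every infinite-dimensional reflexive space contains a normalized weakly null tree. ∎
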